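# p-adic equidistribution of Hecke orbits on Siegel modular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goren–Kassaei and Herrero–Menares–Rivera-Letelier described the $p$-adic distribution of Hecke orbits of elliptic curves. We determine it for principally polarized abelian varieties of every dimension with good reduction, along every sequence of prime-to-$p$ Hecke operators of growing degree. In dimension at least two a new kind of limit appears: a Dirac mass at a Berkovich point that is not the Gauss point. The main step strengthens the Hecke orbit theorem in characteristic $p$ from density to equidistribution.

## 1. Introduction

### 1.1. Setting

Fix a prime $p$, an integer $g\ge1$, and an integer $N\ge3$ prime to $p$. Let $\mathcal O$ be the valuation ring of $\mathbb C_p$, let $\mathbb F=\overline{\mathbb F}_p$ be its residue field, and let $W=W(\mathbb F)\subset\mathcal O$. Put $\mathbb A=\widehat{\mathbb Z}^p\otimes\mathbb Q$, $G=\mathrm{GSp}_{2g}$ and $G^1=\mathrm{Sp}_{2g}$. Let $K\subset G(\widehat{\mathbb Z}^p)$ be the principal congruence subgroup of level $N$, and let $K^1=K\cap G^1(\mathbb A)$. Haar measures on compact groups have mass one.

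Let $S/W$ be the moduli scheme of principally polarized abelian schemes of dimension $g$ with level-$K$ structure. Let $X=S_{\mathbb F}$, and let $S^{\rm an}$ be the Berkovich analytification of $S_{\mathbb C_p}$.

The $K$-torsor $S_\infty\to S$ classifies triples $\tilde x=(A,\lambda,\theta)$, where $\theta:(\widehat{\mathbb Z}^p)^{2g}\xrightarrow{\sim}T^pA$ is a symplectic similitude. After a choice of roots of unity, $\theta$ has a multiplier $w(\tilde x)\in(\widehat{\mathbb Z}^p)^\times$. The connected components of $S$ and $X$ are the fibres of $w\bmod N$.

The group $G(\mathbb A)$ acts on $S_\infty$, and rational scalars act trivially. Write the similitude factor of $a\in G(\mathbb A)$ as $mu$, with $0<m\in\mathbb Z_{(p)}^\times$ and $u\in(\widehat{\mathbb Z}^p)^\times$. Then $\tilde xa=(A',\lambda',\theta')$ comes with a prime-to-$p$ quasi-isogeny $\phi:A\to A'$ such that
$$\theta'=\phi\theta a,\qquad \phi^*\lambda'=m^{-1}\lambda,\qquad w(\tilde xa)=u\,w(\tilde x).\tag{1}$$

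The normalized Hecke operator and its degree are
$$T_af(x)=\int_Kf(\tilde xka)\,dk,\qquad \deg a=[K:K\cap aKa^{-1}].$$
We write $T_a(x,\cdot)$ for the corresponding probability measure. For $g=1$, $\ell\nmid pN$ and $a=\mathrm{diag}(\ell^{-1},1)\in G(\mathbb Q_\ell)$, this is the classical $T_\ell/(\ell+1)$.

Two points of $S(\mathcal O)$ lie in the same **$p$-adic leaf** if they lie on the same component of $S$ and their polarized $p$-divisible groups are isomorphic over $\mathcal O$. Isomorphisms are required to preserve polarizations exactly. The same definition over $\mathbb F$ gives Oort's **central leaves**. These are smooth, closed in their Newton strata, and finite in the supersingular case [Oo].

By (1), $T_a$ sends a $p$-adic leaf $\mathcal L$ into a single leaf $\mathcal La$. This leaf depends only on $u\bmod N$ and $m\bmod(\mathbb Z_p^\times)^2$, so there are finitely many possibilities for it. The same holds for central leaves.

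### 1.2. Previous results

Over $\mathbb C$, Hecke orbits equidistribute by Clozel–Oh–Ullmo [COU].

Over $\mathbb C_p$, Goren and Kassaei [GK] studied the iterates of one operator $T_\ell$ for $g=1$. Their main theorem concerns a CM point of supersingular reduction and discriminant prime to $p$. It gives a unique stationary measure for a random walk by branches returning to the residue disc, together with Cesàro and almost sure equidistribution.

The strongest results for $g=1$ are due to Herrero, Menares and Rivera-Letelier. They found all limits of $T_n(E)$ [HMR1, HMR2]. They later proved exponential rates, a central limit theorem and a strengthening of the Goren–Kassaei theorem [HMR3].

In higher dimension there are results on $p$-adic nowhere density of Hecke orbits [Fu], and on special loci of curves in $X(1)^2$ [To]. To my knowledge, the limiting distribution of Hecke orbits in $S^{\rm an}$ had not been determined for any $g\ge2$.

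In characteristic $p$, the full prime-to-$p$ Hecke orbit of a point is Zariski dense in its central leaf [Ch1, CO2, DvH]. Lam and Shankar [LS] proved an algebraic analogue of Hecke equidistribution, formulated by Mazur. The ordinary case of Theorem B below should be compared with their work.

### 1.3. New results

**Theorem A.** To each $p$-adic leaf $\mathcal L$ is attached a probability measure $\mu_{\mathcal L}$ on its closure in $S^{\rm an}$, such that for every $x\in\mathcal L$ and every continuous $f:S^{\rm an}\to\mathbb R$,
$$T_af(x)-\int f\,d\mu_{\mathcal La}\longrightarrow0\qquad(a\in G(\mathbb A),\ \deg a\to\infty).$$
Let $\mathcal C$ be the central leaf to which $\mathcal L$ reduces.

1. If $\mathcal C$ is not supersingular, $\mu_{\mathcal L}$ is the Dirac mass at a point $\xi_{\mathcal L}$ reducing to the generic point of $\mathcal C$. For an affine open $U\subset S$ meeting $\mathcal C$ and a regular function $h$ on $U_{\mathbb C_p}$,
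$$|h(\xi_{\mathcal L})|=\max_{y\in\mathcal L\cap U(\mathcal O)}|h(y)|.$$
The point $\xi_{\mathcal L}$ is the Gauss point of a component if and only if $\mathcal C$ is ordinary.
2. If $\mathcal C$ is supersingular, $\mu_{\mathcal L}$ gives equal mass to the residue discs of the points $z\in\mathcal C$. In each disc $\mathcal L$ is one orbit of the compact group $\mathrm{Aut}(A_z[p^\infty],\lambda_z)$, and $\mu_{\mathcal L}$ is invariant under this group.
3. Distinct $p$-adic leaves have disjoint closures. In particular, $\mu_{\mathcal L}$ determines $\mathcal L$.

**Theorem B.** Let $\mathcal C$ be a non-supersingular central leaf and $x\in\mathcal C(\mathbb F)$. Suppose that $\deg a_n\to\infty$ and that $\mathcal Ca_n=\mathcal C'$ for all $n$. Then $T_{a_n}(x,Z)\to0$ for every closed $Z\subset X$ not containing $\mathcal C'$.

For example, let $A/\mathbb F$ be ordinary and principally polarized, with $g\ge4$. Then the proportion of Lagrangian subgroups $L\subset A[\ell]$ for which $A/L$ is a Jacobian tends to zero as the prime $\ell\to\infty$.

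The last theorem is the Goren–Kassaei type statement, for all $g$ and all points of good reduction.

**Theorem C.** Let $\ell\nmid pN$ be prime, and let $a\in G(\mathbb Q_\ell)$ have $\deg a>1$. Let $(x_n)$ be the Markov chain with transition operator $T=T_a$, started at $x\in\mathcal L$. Let $s\ge1$ be minimal with $\mathcal La^s=\mathcal L$.

1. $T^n(x,\cdot)-\mu_{\mathcal La^n}\to0$ weakly.
2. The measure $\mu=\frac1s\sum_{j=0}^{s-1}\mu_{\mathcal La^j}$ is the only $T$-stationary probability measure on the closure of $\bigcup_j\mathcal La^j$. Almost surely, $\frac1n\sum_{i<n}\delta_{x_i}\to\mu$.
3. Suppose that $g\ge2$ and that the central leaf $\mathcal C$ of the reduction $\bar x$ is not supersingular. There is $c>0$ such that $T^n(\bar x,Z)=O_Z(\exp(-cn))$ for every closed $Z\subset X$ containing no $\mathcal Ca^j$. Almost surely, the points $x_{sn+j}$ themselves converge to $\xi_{\mathcal La^j}$.

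We do not treat bad reduction or Hecke operators at $p$. For $g=1$ these are covered by [HMR1, HMR2].

Several ideas are borrowed. Limit measures in the constructible topology come from Gignac [Gi] and Xie [Xi]. The use of endomorphisms and monodromy is inspired by Chai [Ch1, Ch2], and the recurrence argument by Furstenberg's proof of the Borel density theorem. The lifting of Igusa varieties is due to Caraiani–Scholze [CS1]. The passage from a spectral gap to escape from subvarieties parallels work on linear groups, such as [BB].

## 2. Tools

### 2.1. Results used

**(H) The Hecke orbit theorem.** The Zariski closure of the $G(\mathbb A)$-Hecke orbit of $x\in X(\mathbb F)$ contains the central leaf of $x$. This is due to Chai–Oort [CO2]. See also [DvH, Theorem I] and the remark after it on $p=2$.

**(I) Igusa varieties.** Let $\mathcal C$ be a central leaf in a component $X^\circ$, with polarized $p$-divisible group $\mathbb X$. Put $J=\mathrm{Aut}(\mathbb X)$. The functor on $X^\circ$-schemes of polarized isomorphisms $\mathbb X\xrightarrow{\sim}A[p^\infty]$ is represented by a perfect scheme $\mathrm{Ig}$, affine over $X^\circ$. It is a profinite étale $J$-torsor over the perfection of $\mathcal C$. See [CS1, §4.3] and [CS2, §§2.2–2.3]; we take the locus where the similitude factor is $1$.

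If $\mathcal C$ is not supersingular, then $\mathcal C$ is irreducible and its $p$-adic monodromy group is $J$ [CO1]. Hence $\mathrm{Ig}$ is an integral scheme.

**(M) Monodromy.** Let $A$ be a polarized abelian variety over an algebraically closed field of characteristic $p$, and let $\ell\neq p$. Let $\mathfrak m_\ell(A)\subset\mathfrak{gsp}(V_\ell A)$ be the Lie algebra of the Galois image over any finitely generated field of definition. It acts semisimply on $V_\ell A$, with commutant $\mathrm{End}(A)\otimes\mathbb Q_\ell$ (Tate, Zarhin, Mori; see [Za]). The condition $\mathfrak m_\ell(A)\supset\mathfrak{sp}(V_\ell A)$ is independent of $\ell$ [LP, D].

**(G) Group theory.** Matrix coefficients of a unitary representation of $G^1(\mathbb Q_\ell)$ without nonzero invariant vectors vanish at infinity [HM]. Every proper open subgroup of $G^1(\mathbb Q_\ell)$ is compact [Pr]. For $g\ge2$, this group has Kazhdan's property (T).

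**(A) Adelic mixing.** Let $I/\mathbb Q$ be simply connected and absolutely almost simple. Matrix coefficients of mean-zero functions in $L^2(I(\mathbb Q)\backslash I(\mathbb A_{\mathbb Q}))$ vanish at infinity [GMO, §1].

**(B) Minimal compactifications** [FC, Chapters V and VII]. For open $K'\subset K$, the variety $X_{K'}$ has a projective compactification to which the Hodge line bundle $\omega$ extends as an ample line bundle. Level-change maps and Hecke translations extend to finite maps preserving $\omega$. All these data are defined over $\mathbb F_p$.

### 2.2. Two lemmas

In this subsection any level $N\ge1$ prime to $p$ is allowed. We have $\deg a=\prod_q\deg a_q$. For a fixed prime $q$, the degree of $a_q$ is bounded exactly when $a_q$ is bounded modulo the centre.

Let either $H=G^1(\mathbb A)$ and $a\in G(\mathbb A)$, or $H=G^1(\mathbb Q_q)$ and $a\in G(\mathbb Q_q)$. The group $K$ is normal in $G(\widehat{\mathbb Z}^p)$, and its diagonal elements realize all its similitude factors. So the Cartan decomposition gives $K=(K\cap H)(K\cap aKa^{-1})$. Thus $T_a$ may be computed by averaging over $K\cap H$. For a $K$-fixed vector $f$ in a unitary representation $\pi$ of $G(\mathbb A)$, it follows that
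$$\|T_af\|^2=\int_{K\cap H}\langle\pi(a^{-1}ka)f,f\rangle\,dk.\tag{2}$$

**Lemma 2.1.** If a continuous function $\psi$ on $H$ vanishes at infinity, then $\int_{K\cap H}\psi(a^{-1}ka)\,dk\to0$ as $\deg a\to\infty$.

*Proof.* The set of $k$ for which $a^{-1}ka$ lies in a given coset of $K\cap H$ is empty or a coset of $K\cap H\cap aKa^{-1}$. It therefore has measure at most $1/\deg a$. A compact subset of $H$ is covered by finitely many cosets of $K\cap H$. ∎

**Lemma 2.2.** Let $\beta\in M_{2g}(\mathbb A)$ have a characteristic polynomial with rational coefficients and at least two distinct roots. The measure of the set of $k\in K$ for which $(ka)^{-1}\beta ka$ is integral tends to zero as $\deg a\to\infty$.

*Proof.* We may enlarge $K$ to $G(\widehat{\mathbb Z}^p)$ and take $a$ diagonal. At a prime $q$, we may assume that in the standard symplectic basis
$$a_qv_i=q^{s_i}v_i,\qquad a_qv_i'=q^{s-s_i}v_i',\qquad s_1\le\dots\le s_g\le s/2.$$
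Put $t=\lceil s/2-s_1\rceil$. Along a subsequence we can choose $q$ so that either $q$ is fixed and $t\to\infty$, or $q\to\infty$ and $t\ge1$.

Consider the $v_i'$-coordinates of $(ka)^{-1}\beta ka\,v_1$. Their integrality implies
$$P_i(k):=\langle k^{-1}\beta k\,v_1,v_i\rangle\in q^t\mathbb Z_q\qquad(1\le i\le g).$$
Over a field where $\beta$ is not scalar, the $P_i$ do not all vanish identically on $G$. Otherwise, for every vector $v$, the vector $\beta v$ would lie in every Lagrangian containing $v$, hence in the line spanned by $v$.

For fixed $q$, the measure of the set defined by these congruences tends to that of a proper subvariety, which is zero. For large $q$, the matrix $\beta_q$ is integral and non-scalar modulo $q$. The congruences then confine $k\bmod q$ to a hypersurface of bounded degree in $G_{\mathbb F_q}$, which has measure $O(1/q)$. ∎

## 3. Proof of Theorem B

Give the set $|X|$ of all scheme-theoretic points the constructible topology. It is compact, metrizable and countable, and locally closed subvarieties are open and closed in it. So every sequence of probability measures has a weakly convergent subsequence, and every measure is a sum of atoms. Hecke operators preserve continuous functions. We must show that the atoms of our limit measures are generic points of central leaves.

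For a prime $r\ne p$, the **$r$-orbit** of $\eta\in|X|$ is the image in $|X|$ of $\tilde\eta\,KG^1(\mathbb Q_r)$, where $\tilde\eta\in|X_\infty|$ lies over $\eta$. The $r$-orbits partition each central leaf.

### 3.1. An invariant measure

For $\zeta\in|X_{K'}|$, let $d(\zeta)\ge1$ be the $\omega$-degree of its closure in the minimal compactification.

The fibre of $|X_\infty|$ over $\eta\in|X|$ is one $K$-orbit. Give it the $K$-invariant measure of mass $d(\eta)$, and let $\tau$ be the sum of these measures. If $\zeta\in|X_{K'}|$ lies over $\eta$, the projection formula shows that the fibre over $\zeta$ has mass
$$d(\eta)\frac{[\mathbb F(\zeta):\mathbb F(\eta)]}{[K:K']}=\frac{d(\zeta)}{[K:K']}.$$
By (B) and unimodularity of $G(\mathbb A)$, the measure $\tau$ is $G(\mathbb A)$-invariant.

Thus $L^2(\tau)$ is a unitary representation. It is continuous because the indicator functions of these fibres are smooth vectors with dense span. Its $K$-fixed vectors are functions on $|X|$, and they satisfy
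$$\sup|f|^2\le\sum_\eta d(\eta)|f(\eta)|^2=\|f\|^2.\tag{3}$$

**Lemma 3.1.** If the $r$-orbit of $\eta$ is infinite, then the indicator function $1_\eta$ is orthogonal to the $G^1(\mathbb Q_r)$-invariant vectors.

*Proof.* The projection $f$ of $1_\eta$ to the invariant vectors is $K$-fixed and supported on the $r$-orbit of $\eta$. If $f\neq0$, then $|f|$ attains its maximum on a nonempty finite set, by (3). Since $T_bf=f$ for all $b\in G^1(\mathbb Q_r)$, this set is the whole orbit, a contradiction. ∎

### 3.2. Sequences unbounded at one prime

**Proposition 3.2.** Let $\sigma_n$ be probability measures on $|X|$, and let $a_n\in G(\mathbb Q_r)$ with $\deg a_n\to\infty$. If $\int T_{a_n}(\zeta,\cdot)\,d\sigma_n(\zeta)\to\nu$, then every atom of $\nu$ has a finite $r$-orbit.

*Proof.* Put $K_0=K\,G(\mathbb Z_r)$. Let $P_a$ be the average of the translations by elements of $K_0aK_0$. On nonnegative functions, $T_a\le[K_0:K]^2P_a$.

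Call a diagonal element of $G(\mathbb Q_r)$ dominant if all positive roots have nonnegative valuation on it. Let $c,b$ be dominant. If $k\in G(\mathbb Z_r)$ is congruent to $1$ modulo $r$, its Iwahori factorization shows that $ckb\in K_0cbK_0$. Hence
$$P_{cb}\le|G(\mathbb F_r)|\,P_cP_b .$$

Write $a_n\in K_0d_nK_0$ with $d_n$ dominant. Along a subsequence, the valuation of one fixed simple root on $d_n$ tends to infinity. Choose a diagonal $b\in G^1(\mathbb Q_r)$ on which this root has positive valuation and the other simple roots have valuation zero.

For each $j$, the element $d_nb^{-j}$ is dominant for large $n$. Applying the two inequalities and passing to a weak limit gives
$$\nu\le C\int P_{b^j}(\zeta,\cdot)\,d\sigma^{(j)}(\zeta),$$
where $\sigma^{(j)}$ is a probability measure and $C$ is independent of $j$. By (3),
$$\nu(\{\eta\})\le C\,\|P_{b^j}1_\eta\|.$$

Suppose the $r$-orbit of $\eta$ is infinite. By Lemma 3.1, the $K_0$-average of $1_\eta$ is orthogonal to the $G^1(\mathbb Q_r)$-invariant vectors. Apply (G), (2) and Lemma 2.1 at level $K_0$. They give $\|P_{b^j}1_\eta\|\to0$, so $\eta$ is not an atom. ∎

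### 3.3. Sequences trivial at an auxiliary prime

The preceding argument does not apply to $T_q$ as the prime $q$ tends to infinity. For such sequences we use the endomorphisms of the starting point.

Let $x\in X(\mathbb F)$ and $D=\mathrm{End}(A_x)\otimes\mathbb Q$, with Rosati involution $\dagger$. Call a prime $\ell\ne p$ **split for $x$** if $D$ is generated by finitely many $\dagger$-stable subalgebras $F$ with $F\otimes\mathbb Q_\ell\cong\mathbb Q_\ell^{2g}$.

There are infinitely many such primes. Indeed, $D$ has a basis of symmetric and skew elements, and each of these lies in a maximal $\dagger$-stable commutative subalgebra $F$. Positivity of $\dagger$ makes $F$ reduced. The centralizer of $F$ is spanned by symmetric and skew elements, so it equals $F$ by maximality. Tate's theorem then gives $\dim F=2g$. Now take $\ell$ totally split in these finitely many algebras.

**Proposition 3.3.** Let $x\in X(\mathbb F)$ be non-supersingular, and let $\ell$ be split for $x$. Suppose that $a_n$ has trivial $\ell$-component, that $\deg a_n\to\infty$, and that $T_{a_n}(x,\cdot)\to\nu$. Then every atom $\eta$ of $\nu$ satisfies $\mathfrak m_\ell(A_{\bar\eta})\supset\mathfrak{sp}_{2g}$, and its $\ell$-orbit is $\{\eta\}$.

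*Proof.* Write $K=K_\ell K^\ell$ and $X'=X_\infty/K^\ell$. The group $G(\mathbb Q_\ell)$ acts continuously on $|X'|$, which is compact and metrizable in the constructible topology.

Fix $\tilde x$ over $x$. Its level structure embeds $D$ in $M_{2g}(\mathbb A)$ and $D\otimes\mathbb Q_\ell$ in $\mathrm{End}(V)$, where $V=\mathbb Q_\ell^{2g}$. Put $\nu_n'=\int_{K^\ell}\delta_{\tilde xka_n}dk$, viewed on $|X'|$. After passing to a subsequence, $\nu'_n$ converges to a measure $\nu'$ lying over $\nu$.

*Step 1: symmetries of $\nu'$.* Let $F$ be one of the generating subalgebras. It decomposes $V$ into $2g$ lines. The involution $\dagger$ fixes no primitive idempotent of $F\otimes\mathbb Q_\ell$, since the image of such an idempotent would be a nondegenerate line in a symplectic space. Hence $\mathfrak t_F=(F\otimes\mathbb Q_\ell)\cap\mathfrak{gsp}(V)$ is a split Cartan subalgebra. It generates $F\otimes\mathbb Q_\ell$ as an algebra.

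Write the primes of $F$ over $\ell$ as $\mathfrak l_i,\mathfrak l_i^\dagger$ for $1\le i\le g$. Let $\gamma$ generate a positive power of $\prod_i\mathfrak l_i^{5^i}$, and put $\alpha=\gamma/\gamma^\dagger$. Then $\alpha\alpha^\dagger=1$, and $\alpha$ is a unit away from $\ell$. Replace $\alpha$ by a power, so that it is a unit of $\mathrm{End}(A_x)[1/\ell]$ whose components away from $\ell$ lie in $K^\ell$.

Now $\tilde x\alpha=\tilde x$, and $\alpha_\ell$ commutes with $K^\ell a_n$. Therefore $\alpha_\ell\in G^1(\mathbb Q_\ell)$ preserves every $\nu_n'$, and hence $\nu'$. By the choice of the exponents $5^i$, the roots of $\mathfrak t_F$ take values with pairwise distinct nonzero valuations on $\alpha_\ell$.

*Step 2: recurrence.* The fibre $\Sigma\subset|X'|$ over $\eta$ is one $K_\ell$-orbit, and $\nu'(\Sigma)>0$. Apply Poincaré recurrence to a countable basis of open sets of $\Sigma$. We obtain a point $\eta'\in\Sigma\cap\operatorname{supp}\nu'$ such that, for each of the finitely many $\alpha$, there are $n_j\to\infty$ and $k_j\to1$ in $K_\ell$ with
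$$\eta'\alpha_\ell^{n_j}=\eta'k_j.\tag{4}$$

Transport $\mathfrak m_\ell(A_{\bar\eta})$ by the level structure of $\eta'$ to a subalgebra $\mathfrak m\subset\mathfrak{gsp}(V)$. Replacing $\eta'$ by $\eta'h$ replaces $\mathfrak m$ by $h^{-1}\mathfrak mh$. So (4) gives
$$\alpha_\ell^{-n_j}\mathfrak m\,\alpha_\ell^{n_j}\to\mathfrak m$$
in the Grassmannian.

Suppose the distinct eigenvalues of a diagonalizable automorphism have distinct absolute values. Then the iterates of any subspace converge to a direct sum of subspaces of the eigenspaces. (Choose a basis adapted to the filtration by absolute value, and rescale.) Hence $\mathfrak m$ is a sum of root spaces and a subspace of $\mathfrak t_F$. It follows that the normalizer $\mathfrak h$ of $\mathfrak m$ in $\mathfrak{gsp}(V)$ contains every $\mathfrak t_F$.

In Steps 3 and 4 we assume that $\mathfrak h\neq\mathfrak{gsp}(V)$ and derive a contradiction.

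*Step 3: a central idempotent.* Let $\mathfrak z$ be the centralizer of $\mathfrak m$ in $\mathfrak{gsp}(V)$. By (M), $\mathfrak m$ acts semisimply on $\mathfrak{gsp}(V)$. It acts trivially on $\mathfrak h/\mathfrak m$, so $\mathfrak h=[\mathfrak m,\mathfrak m]\oplus\mathfrak z$.

This sum is orthogonal for the trace form of $V$. The form is nondegenerate on the semisimple algebra $[\mathfrak m,\mathfrak m]$. It is nondegenerate on $\mathfrak z$ because the decomposition $\mathfrak{gsp}=\mathfrak z\oplus[\mathfrak m,\mathfrak{gsp}]$ is orthogonal. So it is nondegenerate on $\mathfrak h$.

Fix one $F$. The set $\Theta$ of roots of $\mathfrak t_F$ in $\mathfrak h$ is then symmetric and closed, and it is not the whole root system. In type $C_g$, the roots are exactly the differences of distinct weights of $V$. Therefore $\chi-\chi'\in\Theta\cup\{0\}$ defines an equivalence relation on the weights, with more than one class. The projector $\varepsilon\in F\otimes\mathbb Q_\ell$ onto one class is non-scalar and commutes with $\mathfrak h$.

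Since $\varepsilon$ commutes with all the Cartan subalgebras of Step 1, it lies in $Z(D)\otimes\mathbb Q_\ell$, where $Z(D)$ is the centre of $D$. Since it commutes with $\mathfrak m$, (M) shows that it comes from an idempotent $\varepsilon_0\in E\otimes\mathbb Q_\ell$, where $E=\mathrm{End}(A_{\bar\eta})$.

*Step 4: the contradiction.* The Galois group of $\mathbb F(\eta)$ acts on $E$ through a finite group, and trivially on $E/NE$. As $N\ge3$, it acts trivially. So $E$ acts on the abelian scheme over a dense open subset $U$ of $\overline{\{\eta\}}$.

For $y'\in|X'|$ over $U$, the level structure gives an embedding $\iota_{y'}:E\otimes\mathbb Q_\ell\to\mathrm{End}(V)$. This depends continuously on $y'$, because its restriction to $E$ is locally constant modulo each power of $\ell$. Thus
$$\Omega=\{y'\text{ over }U:\ \|\iota_{y'}(\varepsilon_0)-\varepsilon\|<1\}$$
is an open and closed neighbourhood of $\eta'$. Consequently $\nu_n'(\Omega)\to\nu'(\Omega)>0$.

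Suppose $y'=\tilde xka_n\in\Omega$, with $k\in K^\ell$. The quasi-isogeny (1) identifies $\mathrm{End}(A_{y'})\otimes\mathbb Q$ with $D$, compatibly with the actions on $V$. So $\iota_{y'}(E)\subset D$, and $\iota_{y'}(\varepsilon_0)$ commutes with $\varepsilon$. A difference $\delta$ of commuting idempotents satisfies $\delta^3=\delta$. Hence $\iota_{y'}(\varepsilon_0)=\varepsilon$.

Intersections of subspaces commute with extension of scalars. Therefore
$$B:=\iota_{y'}(E\otimes\mathbb Q)\cap Z(D)\ne\mathbb Q.$$
Fix an integer $c\ge1$ that multiplies the maximal order of the centre of $E\otimes\mathbb Q$ into $E$. Then $c\,\mathcal O_B\subset\mathrm{End}(A_{y'})$, where $\mathcal O_B$ is the maximal order of $B$.

The étale algebra $Z(D)$ has finitely many subalgebras $B\neq\mathbb Q$. For each, fix $\beta_B\in c\,\mathcal O_B\setminus\mathbb Q$. We have shown that if $\tilde xka_n\in\Omega$, then one of the matrices $(ka_n)^{-1}\beta_Bka_n$ is integral. Lemma 2.2 gives $\nu'_n(\Omega)\to0$, a contradiction.

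*Step 5: conclusion.* So $\mathfrak m$ is an ideal of $\mathfrak{gsp}(V)$. If it consisted of scalars, $E$ would have rank $4g^2$ and $A_{\bar\eta}$ would be supersingular. But $\eta$ lies in the Newton stratum of $x$. Hence $\mathfrak m\supset\mathfrak{sp}(V)$.

The stabilizer of $\eta'$ in $K_\ell$ is the geometric monodromy group. It contains the commutators of the arithmetic monodromy group, so it is open in $G^1(\mathbb Q_\ell)$. Comparing multipliers in (4) gives $k_j\in G^1(\mathbb Q_\ell)$. The stabilizer of $\eta'$ in $G^1(\mathbb Q_\ell)$ is therefore open and contains the unbounded sequence $\alpha_\ell^{n_j}k_j^{-1}$. By (G), it is all of $G^1(\mathbb Q_\ell)$. ∎

### 3.4. Finite orbits

**Proposition 3.4.** Let $\mathcal C$ be a non-supersingular central leaf and $r\ne p$ a prime. A point of $\mathcal C$ with finite $r$-orbit is the generic point of $\mathcal C$.

*Proof.* Among such points choose $\eta$ whose closure has minimal dimension, and let $\Lambda$ be its $r$-orbit. It suffices to show that this dimension is $\dim\mathcal C$.

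Let $x$ be a closed point of $\overline{\{\eta\}}\cap\mathcal C$. Let $\nu$ be a limit of measures $T_{b_n}(x,\cdot)$, with $b_n\in G^1(\mathbb Q_r)$ and $\deg b_n\to\infty$. Hecke correspondences are finite étale, so the closure of a Hecke-stable set is Hecke-stable. The atoms of $\nu$ therefore lie in $\overline\Lambda\cap\mathcal C$. By Proposition 3.2 and minimality, they lie in $\Lambda$. Proposition 3.3 now gives:

$(*)$ *If $\ell\ne r$ is split for some closed point of $\overline{\{\eta\}}\cap\mathcal C$, then $\mathfrak m_\ell(A_{\bar\eta})\supset\mathfrak{sp}_{2g}$ and $\Lambda$ is a union of $\ell$-orbits.*

The hypothesis holds for at least one $\ell$. By (M), the inclusion $\mathfrak m_\ell(A_{\bar\eta})\supset\mathfrak{sp}_{2g}$ therefore holds for every $\ell\ne p$.

Fix any $\ell\ne p$. The arithmetic monodromy group contains an element with $2g$ eigenvalues in $\mathbb Q_\ell$, no ratio of two of which is a root of unity. This is an open condition. By Chebotarev's theorem, it holds for the Frobenius of some closed point $x$ of $\overline{\{\eta\}}\cap\mathcal C$. Tate's theorem gives $\mathrm{End}(A_x)\otimes\mathbb Q_\ell\cong\mathbb Q_\ell^{2g}$, so $\ell$ is split for $x$.

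Thus $(*)$ applies to every $\ell\ne p,r$. The preimage $\tilde\Lambda\subset|X_\infty|$ of $\Lambda$ is therefore stable under the normal subgroup $KG^1(\mathbb A)$ of $G(\mathbb A)$.

For $h\in G(\mathbb A)$, the set $\tilde\Lambda h$ is then the preimage of a set $\Lambda_h\subset|X|$. Invariance of $\tau$ gives $\sum_{\zeta\in\Lambda_h}d(\zeta)=\sum_{\zeta\in\Lambda}d(\zeta)$. The Hecke action is defined over $\mathbb F_p$, so a finite field of definition of $\overline\Lambda$ is also one for every $\overline{\Lambda_h}$.

A projective variety has only finitely many effective cycles of bounded degree over a given finite field. So there are finitely many sets $\Lambda_h$. The union of their closures is a closed $G(\mathbb A)$-Hecke-stable set that meets $\mathcal C$ and has the same dimension as $\overline{\{\eta\}}$. By (H), it contains $\mathcal C$. ∎

### 3.5. End of the proof

Let $\nu$ be a limit of a subsequence of $T_{a_n}(x,\cdot)$. It is supported on $\mathcal C'$. Choose $\ell$ split for $x$, and write $a_n=a_{n,\ell}\,a_n^\ell$. After passing to a further subsequence, there are two cases.

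If $\deg a_{n,\ell}\to\infty$, apply Proposition 3.2 with $\sigma_n=T_{a_n^\ell}(x,\cdot)$.

If $\deg a_{n,\ell}$ is bounded, multiply $a_n$ by a rational scalar and pass to a subsequence, so that $Ka_{n,\ell}K$ is constant. Then $T_{a_n}(x,\cdot)$ is a fixed finite convex combination of measures $T_{a_n^\ell}(y,\cdot)$, with $\deg a_n^\ell\to\infty$. Each $y$ has the same endomorphism algebra with involution as $x$, so Proposition 3.3 applies.

In both cases every atom of $\nu$ has a finite $\ell$-orbit. By Proposition 3.4, $\nu$ is the Dirac mass at the generic point of $\mathcal C'$. Since $Z$ is open and closed in $|X|$ and misses this point, Theorem B follows. ∎

## 4. Proof of Theorem A

### 4.1. Parametrizing a p-adic leaf

Let $\mathcal G/\mathcal O$ be the polarized $p$-divisible group of a point of $\mathcal L$. Put $\mathbb X=\mathcal G_{\mathbb F}$, and let $\mathrm{Ig}$ be as in (I).

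Since $S$ is of finite type, an $\mathcal O$-point of $S$ agrees with its reduction modulo some non-unit $\varpi$ dividing $p$. So we can fix an isomorphism $\mathcal G_{\mathcal O/\varpi}\cong\mathbb X_{\mathcal O/\varpi}$ lifting the identity.

Let $U\subset S$ be an affine open meeting $\mathcal C$, and let $\operatorname{Spec}R$ be its preimage in $\mathrm{Ig}$. Put
$$\mathcal R=W(R)\,\widehat\otimes_W\,\mathcal O,\qquad\text{so that}\qquad\mathcal R/\varpi=R\otimes_{\mathbb F}\mathcal O/\varpi .$$
Over $\mathcal R/\varpi$, the $p$-divisible group of the universal abelian scheme is identified with $\mathcal G$. By the Serre–Tate theorem [Ka], the constant group $\mathcal G$ defines compatible lifts of this abelian scheme over all $\mathcal R/\varpi^n$. The polarization and level structure lift too. We obtain a morphism
$$\Phi:\operatorname{Spec}\mathcal R\to U_{\mathcal O}.$$

Let $\mathcal O'$ be the valuation ring of a complete algebraically closed extension of $\mathbb C_p$.

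**Lemma 4.1.** The $\mathcal O$-algebra homomorphisms $\mathcal R\to\mathcal O'$ correspond, through $\Phi$, to pairs consisting of a point $y\in U(\mathcal O')$ on the component of $\mathcal L$ and a polarized isomorphism $\mathcal G_{\mathcal O'}\cong A_y[p^\infty]$.

*Proof.* By Serre–Tate, such pairs correspond to their reductions modulo $\varpi$. By (I), these correspond to $\mathbb F$-algebra homomorphisms $R\to\mathcal O'/\varpi$. Since $R$ is perfect, each of these lifts uniquely to $W(R)\to\mathcal O'$. ∎

In particular, $\mathcal L\to\mathcal C(\mathbb F)$ is surjective.

Let $\widehat{\mathcal L}\subset S^{\rm an}$ be the set of points defined by all such $y$, as $U$ and $\mathcal O'$ vary. By the lemma, it is a finite union of images of Berkovich spectra $\mathcal M(\mathcal R[1/p])$. So it is compact and contains the closure of $\mathcal L$. Its points reduce into $\mathcal C$, and $T_a$ sends it into $\widehat{\mathcal La}$.

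*Proof of Theorem A(3).* If $\widehat{\mathcal L}$ meets $\widehat{\mathcal L'}$, then the two leaves lie on the same component and their groups become isomorphic over some $\mathcal O'$. By [SW, Theorem B], homomorphisms of $p$-divisible groups over $\mathcal O$ or $\mathcal O'$ are exactly the maps of Tate modules preserving the Hodge–Tate filtration. So the isomorphism descends to $\mathcal O$, and $\mathcal L=\mathcal L'$. ∎

### 4.2. Non-supersingular leaves

Here $R$ is a domain, by (I). Choose an $\mathbb F$-basis $(r_i)$ of $R$. Every element of $\mathcal R$ is uniquely a sum $\sum c_i[r_i]$ with $c_i\in\mathcal O$ and $c_i\to0$. The norm $\max|c_i|$ is multiplicative, because the reduction of $\mathcal R$ modulo the maximal ideal of $\mathcal O$ is the domain $R$. Define $\xi_{\mathcal L}\in U^{\rm an}$ by
$$|h(\xi_{\mathcal L})|=\|\Phi^*h\|.$$

**Lemma 4.2.** Let $h$ be a regular function on $U_{\mathbb C_p}$. Then $|h(y)|\le|h(\xi_{\mathcal L})|$ for all $y\in\widehat{\mathcal L}$ reducing into $U$. Equality holds whenever $y$ reduces into a certain dense open subset of $\mathcal C$, depending on $h$.

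*Proof.* Both assertions are clear from Lemma 4.1 if $\Phi^*h=0$. Otherwise write $\Phi^*h=cv$, with $c\in\mathbb C_p$ and $\|v\|=1$. If $y$ comes from $\chi:\mathcal R\to\mathcal O'$, then $|h(y)|=|c||\chi(v)|\le|c|$. Equality holds unless the nonzero element $\bar v\in R$ vanishes at the reduction of $\chi$.

The map $\operatorname{Spec}R\to\mathcal C\cap U$ is an integral surjective morphism of integral schemes. So the zero locus of $\bar v$ has a proper closed image. The complement of this image is the required open set. ∎

The topology of $U^{\rm an}$ is generated by the functions $|h|$. Hence:

$(**)$ *Every neighbourhood of $\xi_{\mathcal L}$ contains all points of $\widehat{\mathcal L}$ that reduce into some dense open subset of $\mathcal C$.*

Since $\mathcal L\to\mathcal C(\mathbb F)$ is surjective, $(**)$ shows that $\xi_{\mathcal L}$ lies in the closure of $\mathcal L$ and is independent of all choices. Lemma 4.2 gives the maximum formula.

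By construction, $\xi_{\mathcal L}$ reduces to the generic point of $\mathcal C$. The Gauss point of a component is the unique point reducing to the generic point of that component, and $\mathcal C$ is dense in its component exactly when it is ordinary.

Put $\mu_{\mathcal L}=\delta_{\xi_{\mathcal L}}$. Convergence may be checked along sequences for which $\mathcal La_n$ is constant. For these it follows from Theorem B and from $(**)$ applied to $\mathcal La_n$. This proves Theorem A for non-supersingular leaves.

### 4.3. Supersingular leaves

Now $\mathcal C$ is finite, and $\mathrm{Ig}(\mathbb F)$ is a finite union of $J$-torsors, one for each point of $\mathcal C$. Choose $U\supset\mathcal C$. Then $R$ is the ring of locally constant functions $\mathrm{Ig}(\mathbb F)\to\mathbb F$, and $\mathcal R$ is the ring of continuous functions $\mathrm{Ig}(\mathbb F)\to\mathcal O$.

By Lemma 4.1, $\Phi$ gives a continuous surjection $\mathrm{Ig}(\mathbb F)\to\mathcal L$. It sends $(z,\rho)$ to the unique lift $y$ of $z$ for which $\rho$ lifts to an isomorphism $\mathcal G\cong A_y[p^\infty]$. Define $\mu_{\mathcal L}$ as the image of the $J$-invariant probability measure that gives the torsors equal mass. It has the properties in Theorem A(2). It remains to prove convergence.

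Let $x\in\mathcal L$ and $\deg a_n\to\infty$. Write the similitude factor of $a_n$ as $m_nu_n$, as in (1). Pass to a subsequence and multiply $a_n$ on the right by elements of $K$. We may then assume that $u_n=u$ and $m_n=mt_n^2$, with $m=m_1$ and $t_n\in\mathbb Z_p^\times$. The leaf $\mathcal L'=\mathcal La_n$ has group $\mathcal G'=(A_x[p^\infty],m^{-1}\lambda_x)$. Take $\mathcal G=(A_x[p^\infty],\lambda_x)$, and fix $\tilde x\in S_\infty(\mathcal O)$ over $x$.

Let $Y$ be the set of pairs $(\tilde z,\rho)$, where $\tilde z\in S_\infty(\mathbb F)$ has multiplier $w(\tilde x)$ and $\rho:\mathcal G_{\mathbb F}\cong A_z[p^\infty]$ is a polarized isomorphism. Define $Y'$ likewise, using $u\,w(\tilde x)$ and $\mathcal G'$. The group $J\times G^1(\mathbb A)$ acts on both sets, and $Y'/K^1$ is the Igusa set of $\mathcal L'$.

Each of $Y,Y'$ has the standard description $I(\mathbb Q)\backslash\big(I(\mathbb Q_p)\times I(\mathbb A)\big)$. Here $I$ is the group of polarization-preserving self-quasi-isogenies of a base point. It is a form of $G^1$ that is compact at infinity, with $I(\mathbb A)=G^1(\mathbb A)$ and with $J$ open in $I(\mathbb Q_p)$.

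To recall why, note that positive definite Hermitian forms of equal rank over a definite rational quaternion algebra are isometric. So any point admits a polarization-preserving quasi-isogeny to the base point. Comparing $\rho$ and the level structures gives its adelic class. Conversely, an adelic class defines a point by modifying lattices.

By weak approximation, $J\times G^1(\mathbb A)$ acts transitively. So each of $Y,Y'$ has a unique invariant probability measure. As $N\ge3$, the open subgroup $J\times K^1$ acts freely, and its orbits have equal mass. Thus the measure on $Y'$ pushes forward to $\mu_{\mathcal L'}$.

With $\phi$ as in (1), define
$$\Psi_n:Y\to Y',\qquad(\tilde z,\rho)\mapsto(\tilde za_n,\ t_n\phi\rho).$$
This is a $J$-equivariant homeomorphism satisfying $\Psi_n(yh)=\Psi_n(y)\,a_n^{-1}ha_n$ for $h\in G^1(\mathbb A)$. It therefore preserves the invariant probability measures.

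Let $y_0\in Y$ be the reduction of $(\tilde x,\mathrm{id})$. For $k\in K^1$, the point of $\mathcal L'$ defined by $\Psi_n(y_0k)$ is the image of $\tilde xka_n$, because $t_n\phi$ is defined over $\mathcal O$.

It now suffices to show that, for each locally constant function $\varphi$ of mean zero on $Y'/K^1$, the functions
$$\varphi_n(y)=\int_{K^1}\varphi(\Psi_n(yk))\,dk$$
satisfy $\varphi_n(y_0)\to0$. Let $\pi$ denote translation on $L^2(Y')$. As in (2),
$$\|\varphi_n\|_{L^2(Y)}^2=\int_{K^1}\langle\pi(a_n^{-1}ka_n)\varphi,\varphi\rangle\,dk .$$
This tends to zero by (A) and Lemma 2.1. If $\varphi$ is invariant under an open subgroup $J'\subset J$, then every $\varphi_n$ is constant on $y_0(J'\times K^1)$. This fixed set has positive measure, so $\varphi_n(y_0)\to0$. Theorem A is proved. ∎

## 5. Proof of Theorem C

### 5.1. Parts (1) and (2)

Write $T^n=\sum_bp_n(b)T_b$, a convex combination over double cosets in $G(\mathbb Q_\ell)$. Every $b$ that occurs satisfies $\mathcal Lb=\mathcal La^n$.

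Harish-Chandra's spherical function $\Xi$ is positive and invariant under the centre, and $\Xi(a)<1$. Its functional equation gives $\sum_bp_n(b)\Xi(b)=\Xi(a)^n\to0$. So the total weight of the $b$ of bounded degree tends to zero. Part (1) now follows from Theorem A.

Part (1) also holds for every starting point $y$ in the closure of $\mathcal L$. In the supersingular case $\mathcal L$ is already compact. Otherwise, apply Proposition 3.2 with $\sigma_n=\delta_{\bar y}$, followed by Proposition 3.4 and $(**)$.

The closure of $\bigcup_j\mathcal La^j$ is compact, metrizable and $T$-stable, and $T$ preserves continuous functions on it. We have shown that $\frac1n\sum_{i<n}T^if\to\int f\,d\mu$ pointwise on this set, for every continuous $f$. Hence $\mu$ is stationary. By dominated convergence, it is the only stationary probability measure.

Breiman's theorem [Br] says that, for a Feller chain on a compact metrizable space with a unique stationary measure, the empirical measures converge almost surely to that measure. This proves (2).

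### 5.2. Part (3)

Let $\mathcal C^+$ be the union of the finitely many leaves $\mathcal Ch$, for $h\in G(\mathbb A)$. It is locally closed, and these leaves all have the same dimension. Let $\mathcal N\subset|\mathcal C^+|$ be the complement of their generic points. It is Hecke-stable.

*A spectral gap.* We claim that $T$ has norm $\varrho<1$ on the $K$-fixed vectors of $L^2(\tau)$ supported on $\mathcal N$. By Lemma 3.1 and Proposition 3.4, these vectors are orthogonal to the $G^1(\mathbb Q_\ell)$-invariant ones.

Suppose unit vectors $f_i$ of this kind had $\|Tf_i\|\to1$. The integral in (2) is a finite average, so the $f_i$ would be almost invariant under $a^{-1}G^1(\mathbb Z_\ell)a$. They are also fixed by $G^1(\mathbb Z_\ell)$. These are distinct maximal compact subgroups, so they generate $G^1(\mathbb Q_\ell)$ by (G). This contradicts property (T). By (3), we conclude that
$$\sup T^j1_\eta\le\varrho^jd(\eta)^{1/2}\qquad(\eta\in\mathcal N).\tag{5}$$

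*Induction on dimension.* We prove that for each $e<\dim\mathcal C$ there are $C_e,c_e>0$ such that
$$T^n(\zeta,Z)\le C_e\,d(\eta)\exp(-c_en)\tag{6}$$
for all $\zeta\in|\mathcal C^+|$ and all $\eta\in\mathcal N$ whose closure $Z$ has dimension $e$.

For $j\ge1$, there are a finite étale level cover $q_0:X_j\to X$ and Hecke maps $q_1,\dots,q_M:X_j\to X$ such that
$$(T^jf)\circ q_0=\frac1M\sum_{i=1}^Mf\circ q_i .$$
We can take $M=(\deg a)^j$ and $X_j$ of level $N\ell^{O(j)}$. So the degrees of the $q_i$ grow at most exponentially in $j$. Put $Z_i=q_i^{-1}(Z)$ for $i\ge1$. It has pure dimension $e$ and degree $\deg(q_i)\,d(\eta)$.

A projective variety is cut out set-theoretically by forms whose degree equals its own. Hence $Z$ is cut out by sections of $\omega^{\kappa d(\eta)}$ on the minimal compactification, with $\kappa$ independent of $\eta$.

Let $Y$ be an irreducible component of some $Z_i$, and suppose $Y\not\subset Z_{i'}$. One of these sections, pulled back by $q_{i'}$, is nonzero on $Y$. So $Y\cap Z_{i'}$ lies in a closed set of pure dimension $e-1$ and degree at most $\kappa\,d(\eta)\deg Y$.

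Let $Z'$ be the image under $q_0$ of the union of all these closed sets. Its total degree is at most $B^jd(\eta)^2$, for a constant $B$ independent of $j$ and $\eta$. If $e=0$, then $Z'$ is empty.

Let $\zeta\notin Z'$ satisfy $T^j1_Z(\zeta)>0$. A lift of $\zeta$ to $X_j$ lies on some component $Y$. It lies in exactly those $Z_i$ that contain $Y$. Therefore
$$T^j1_Z(\zeta)=T^j1_Z(\zeta')=T^j1_\eta(\zeta'),$$
where $\zeta'$ is the image under $q_0$ of the generic point of $Y$. The last equality holds because Hecke correspondences preserve dimension. By (5),
$$T^j1_Z\le\varrho^jd(\eta)^{1/2}+1_{Z'}.$$

For $e=0$, this proves (6). Let $e>0$. We have $Z'\subset\overline{\mathcal C^+}$, and $\mathcal C^+$ is open in its closure. So every component of $Z'$ that meets $\mathcal C^+$ has its generic point in $\mathcal N$. The induction hypothesis gives, for $1\le j\le n$ and $\zeta\in|\mathcal C^+|$,
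$$T^n(\zeta,Z)\le\varrho^jd(\eta)^{1/2}+C_{e-1}B^jd(\eta)^2\exp(-c_{e-1}(n-j)).$$
Take $j=\lceil\epsilon n\rceil$ with $\epsilon>0$ small. The right side is then $O(d(\eta)^2\exp(-c'n))$ for some $c'>0$. A probability is at most its own square root, so (6) follows.

Finally, let $Z$ be any closed set containing no $\mathcal Ca^j$. Its intersection with $\bigcup_j\mathcal Ca^j$ is covered by the closures of finitely many points of $\mathcal N$. So (6) gives the exponential bound, with $c=\min_ec_e$.

There are only countably many such $Z$. By the Borel–Cantelli lemma, almost surely the reduced walk visits each of them only finitely often. By $(**)$, it follows that $x_{sn+j}\to\xi_{\mathcal La^j}$. ∎
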